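\documentclass[12pt,twoside]{amsart}
\usepackage{amsthm,amsfonts,amssymb}

\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\cI}{{\mathcal I}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\Area}{\operatorname{Area}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\gon}{\operatorname{gon}}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\tr}{\operatorname{tr}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\begin{document}

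\title{Higher Seshadri constants of Jacobians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine, up to absolute constants, the Seshadri constants of all dimensions of the
Jacobian of a very general curve of genus $g$. The $j$-dimensional constant is of order $\sqrt{gj}$.
For an arbitrary Jacobian, we show that a curve lies on a difference variety
if the ratio between its degree and its multiplicity at the origin is small
compared to the normalized first eigenvalue of the Laplacian.
\end{abstract}

\maketitle


\section*{Introduction}


A classical problem in Algebraic Geometry asks how singular a subvariety of given degree can be.
We consider it when the ambient space is a Jacobian.

Let $C$ be a smooth complex projective curve of genus $g\ge 2$, with polarized Jacobian $(J,\theta)$.
For a subvariety $Z\subseteq J$ of dimension $j\ge 1$ which passes through the origin, set
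$$
\delta(Z)=\sqrt[j]{\frac{(\theta^j\cdot Z)}{\mult_0(Z)}}.
$$
The {\em $j$-dimensional Seshadri constant} $\delta_j$ of $J$ is the infimum of $\delta(Z)$ over all such $Z$
(see~\cite{BDH+}). The first one is the Seshadri constant of Demailly~\cite{De92}, and the last one is $\sqrt[g]{g!}$.

Lazarsfeld~\cite{Laz96} deduced from the surface $C-C\subseteq J$ that $\delta_1\le \sqrt g$.
The constant $\delta_1$ was computed for $g\le 4$, and for hyperelliptic curves, by Steffens~\cite{St98},
Bauer, Szemberg~\cite{BS01} and Debarre~\cite{Deb04}. Lower bounds in large genus are much weaker.
Nakamaye~\cite{Nak96} showed that $\delta_1\ge 1$. Lazarsfeld bounded $\delta_1$ from below by a multiple of the
squared length of the shortest period, but this is $O(\log g)$ for a Jacobian, by Buser and Sarnak~\cite{BuS94}.
The problem is to find the true size of the Seshadri constants of a very general Jacobian.
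We solve it in all dimensions at once, up to a bounded factor:

\begin{thm}\label{main}
There exists an integer $g_0$ with the following property. If $C$ is a very general curve of genus $g\ge g_0$, then
$$
\frac{\sqrt{gj}}{80}\le \delta_j\le \sqrt{g(j+1)} \quad (1\le j\le g).
$$
\end{thm}

Since $\delta_j\ge \delta_1\ge 1$, the lower bound holds in every genus with a smaller absolute constant.
We do not determine the optimal constants.

The upper bound comes from the difference varieties $C_k-C_k\subseteq J$, where $C_k$ is the $k$-th symmetric
product of $C$. For the lower bound, we have to locate all curves in $J$ whose multiplicity at the origin is
large compared to their degree. The first step applies to every Jacobian:

\begin{thm}\label{spec}
Let $C$ be a curve of genus $g\ge 2$, let $\lambda_1$ be the first non-zero eigenvalue of the Laplacian of a
conformal metric on $C$. Let $\Gamma\subset J$ be a curve through the origin such that
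$$
\delta(\Gamma)<\frac{\lambda_1\cdot \Area(C)}{32\pi}.
$$
Then $\Gamma\subseteq C_k-C_k$, where $k=\lfloor \delta(\Gamma)\rfloor$.
\end{thm}

The model for this statement is the theorem of Welters~\cite{We86} on second order theta functions, which implies that
a curve with $\delta(\Gamma)<2$ lies on $C-C$. In large genus there exist hyperbolic surfaces whose first eigenvalue is
bounded away from zero, and for them the range in Theorem~\ref{spec} is linear in $g$.
The same range turns out to be valid for very general curves, and there we can say more:

\begin{thm}\label{vg}
Let $C$ be a very general curve of genus $g\ge g_0$. Let $\Gamma\subset J$ be a curve through the origin such that
$t=\delta(\Gamma)<g/48$. Then
$$
\Gamma\subseteq n_1C+\cdots+n_lC=\{\cO_C(n_1p_1+\cdots+n_lp_l);\ p_1,\ldots,p_l\in C\}
$$
for some non-zero integers $n_1,\ldots,n_l$ with sum zero, such that $\sum_\alpha|n_\alpha|\le 2t$ and
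$$
l\le 128\, \frac{t^2}{g}.
$$
\end{thm}

So the curves with $\delta(\Gamma)\le t$ sweep out a locus of dimension $O(t^2/g)$.
This order of growth is sharp (Theorem~\ref{wj}).

Several known techniques enter the proofs. We pass from curves to subvarieties through a product inequality
for widths, which is a variant of an inequality of Ambro and Ito~\cite[Section 3]{AI} for successive minima.
The eigenvalue is used only to bound the sections of vector bundles of small slope, by the method of
Yang, Yau~\cite{YY80}, as extended to higher rank by Arezzo, Ghigi, Loi~\cite{AGL}.
The main argument (Proposition~\ref{tower}) follows the Harder--Narasimhan filtrations of a tower of Picard sheaves.
It is an elementary counterpart of the positivity lemma of Bayer and Macr\`{\i}~\cite{BM14}, for the stability conditions on
coherent systems of Feyzbakhsh and Novik~\cite{FN}, but it uses no result from these papers.
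Finally, we construct nef divisors on powers of $C$ by specialization, as Kouvidakis~\cite{Ko93} did for $C_2$.
Our special curve lies on a K3 surface, where we use the vector bundle method of Mukai and Lazarsfeld~\cite{Laz86}.

The paper is organized as follows. Section 1 fixes the notation. In Section 2 we compare the Seshadri constants
with the widths of subvarieties. In Section 3 we define a gonality in higher rank, and bound it from below.
Theorems~\ref{spec} and~\ref{vg} are proved in Sections 4 and 5, respectively.
In Section 6 we estimate the multiplicities of difference varieties, and prove Theorem~\ref{main}.


\section{Preliminary}


We work over the complex numbers. Varieties, and in particular curves, are reduced, irreducible and projective.
The letter $C$ denotes a smooth curve of genus $g\ge 2$, and $J=\Pic^0(C)$.
If $k<\gon(C)$, the Abel--Jacobi map $C_k\to \Pic^k(C)$ is a closed embedding.

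\subsection{Multiplicities}

Let $\tilde J\to J$ be the blow-up of the origin, let $E$ be the exceptional divisor, and $h$ the pullback of $\theta$.
If $\tilde Z$ is the proper transform of a subvariety $Z\subseteq J$ of dimension $j\ge 1$, then
$$
(h^j\cdot \tilde Z)=(\theta^j\cdot Z),\quad ((-E)^j\cdot \tilde Z)=-\mult_0(Z)
$$
(see~\cite[Section 4.3]{Fulton}). Moreover, $h\cdot E=0$ and $-E|_E$ is ample.

\subsection{Curves in the Jacobian}\label{cj}

Let $f\colon B\to J$ be a non-constant morphism from a smooth curve, whose image $\Gamma$ contains the origin.
Let $d=\deg f^*\theta$, let $m$ be the length of the scheme $f^{-1}(0)$. If $B\to \Gamma$ has degree $e$, then
$d=e(\theta\cdot \Gamma)$ and $m=e\mult_0(\Gamma)$. Therefore
$$
\delta(\Gamma)=\frac{d}{m}.
$$
The normalized Poincar\'e bundle pulls back to a line bundle $\cM$ on $B\times C$, of degree zero on the fibers of
both projections, with $\cM|_{\{\gamma\}\times C}\simeq f(\gamma)$. It is trivial on $f^{-1}(0)\times C$, and
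\begin{equation}\label{sq}
(\cM^2)=-2d
\end{equation}
(see~\cite[Chapter VIII, \S 2]{ACGH}). The left hand side does not change if we twist $\cM$ by the pullback of a line bundle on $B$.

\subsection{Slopes}

The slope of a non-zero vector bundle $F$ on $C$ is $\mu(F)=\deg F/\rank F$. By the {\em slopes of $F$} we mean
those of its Harder--Narasimhan factors. Let $b$ be a real number. A coherent sheaf $Q$ on $C$ has a unique subsheaf
$Q^{>b}$, containing the torsion of $Q$, such that $Q^{>b}$ modulo torsion has slopes $>b$, and $Q/Q^{>b}$ is locally free with
slopes $\le b$. A homomorphism $Q'\to Q$ maps $Q'^{>b}$ into $Q^{>b}$. Every non-zero quotient $G$ of $Q^{>b}$ satisfies
$\deg G>b\rank G$.

\subsection{Very general curves}

Fix a smooth family of curves of genus $g$, over an irreducible base, in which every isomorphism class occurs.
A property holds for a {\em very general} curve if it holds outside a countable union of proper closed subsets of the base.


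\section{Seshadri constants versus widths}


\begin{defn}
Let $Z\subseteq J$ be a subvariety of positive dimension through the origin. Its {\em width} is
$$
w(Z)=\sup\{t\ge 0;\ (h-tE)|_{\tilde Z} \text{ is pseudo-effective}\}.
$$
For $1\le j\le g$, let $w_j$ be the infimum of $w(Z)$ over all such $Z$ with $\dim Z\ge j$.
\end{defn}

We have $w_1\le \cdots\le w_g$. If $Z$ is a curve, then $w(Z)=\delta(Z)$.

\begin{lem}\label{cov}
Suppose $t>w(Z)$. Then the union of the curves $0\in \Gamma\subseteq Z$ with $\delta(\Gamma)<t$ is Zariski dense in $Z$.
\end{lem}

\begin{proof}
We may suppose $t$ is rational. The pullback of $h-tE$ to a resolution of $\tilde Z$ is not pseudo-effective.
By~\cite[Theorem 0.2]{BDPP}, it has negative degree on the members of a covering family of irreducible curves.
A general member maps birationally onto a curve $\Gamma\subseteq Z$, and $(\theta\cdot \Gamma)<t\mult_0(\Gamma)$.
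\end{proof}

The next lemma is proved by counting jets and cutting with singular divisors, like the corresponding
inequalities in~\cite[Section 3]{AI}.

\begin{lem}\label{prod}
We have $\delta_1\le \cdots\le \delta_g$, and $w_1\cdots w_j\le \delta_j^j$ for every $j$.
\end{lem}

\begin{proof}
Let $Z\subseteq J$ be a subvariety through the origin, of dimension $j\ge 2$.

Step 1: $\delta(Z)\le w(Z)$. Indeed, let $0<t<\delta(Z)$. As $N\to\infty$, $h^0(Z,N\theta)$ is asymptotic to
$(\theta^j\cdot Z)N^j/j!$, and the length of $\cO_{Z,0}/\fm_0^{\lceil Nt\rceil}$ is asymptotic to $\mult_0(Z)(Nt)^j/j!$.
So some non-zero section of $N\theta|_Z$ vanishes at the origin to order at least $Nt$. Therefore $t\le w(Z)$.

Step 2: $\delta(Z)^j\ge w(Z)\cdot \delta_{j-1}^{j-1}$. Indeed, let $0<t<w(Z)$ be rational. Then $h-tE$ is big on $\tilde Z$,
so we have a numerical equivalence
$$
(h-tE)\cdot \tilde Z\equiv \sum_i c_i\tilde Z_i+W,
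$$
where $c_i>0$, the $Z_i\subset J$ are subvarieties of dimension $j-1$, and $W$ is an effective $\Q$-cycle supported by $E$.
Intersecting with $h^{j-1}$, and then with $(-E)^{j-1}$, we obtain
$$
(\theta^j\cdot Z)=\sum_i c_i(\theta^{j-1}\cdot Z_i),\quad t\mult_0(Z)\le \sum_i c_i\mult_0(Z_i).
$$
Therefore $(\theta^j\cdot Z)\ge t\,\delta_{j-1}^{j-1}\mult_0(Z)$, and we let $t$ tend to $w(Z)$.

The two steps together give $\delta(Z)\ge \delta_{j-1}$. Step 2 gives $\delta_j^j\ge w_j\delta_{j-1}^{j-1}$.
Since $\delta_1\ge w_1$, the second claim follows by induction.
\end{proof}


\section{Gonality in higher rank}


\begin{defn}
Denote by $\beta(C)$ the infimum of $\mu(F)$ over all non-zero semistable vector bundles $F$ on $C$ such that
$h^0(F)\ge 2\rank F$.
\end{defn}

Clearly $\beta(C)\le \gon(C)$. If a non-zero vector bundle $G$ has all its slopes less than $\beta(C)$, its
Harder--Narasimhan filtration shows that
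\begin{equation}\label{bn}
h^0(G)<2\rank G.
\end{equation}

For line bundles, the following is the inequality of Yang and Yau~\cite{YY80}. The proof is that of~\cite{AGL},
adapted to an incomplete space of sections.

\begin{prop}\label{yy}
For every conformal metric on $C$, we have $\lambda_1\cdot \Area(C)\le 8\pi\beta(C)$.
\end{prop}

\begin{proof}
Let $F$ be semistable, with $h^0(F)\ge 2\rank F$. For a subspace $V\subseteq H^0(F)$, let $r(V)$ be the rank of the
subsheaf of $F$ which it generates. Choose $V\ne 0$ such that $\dim V/r(V)$ is maximal. Let $G\subseteq F$ be the subsheaf generated by $V$,
let $n=\dim V$ and $r=r(V)$. Then
$$
n\ge 2r,\quad \deg G\le r\mu(F),\quad r(V')\ge \frac rn \dim V' \ \ \forall\, V'\subseteq V.
$$
The evaluation map induces an element $\omega\in \wedge^rV^\vee\otimes H^0(\det G)$. For each $x\in C$, the vector
$\omega(x)$ is non-zero, and represents the subspace $G_x^\vee\subset V^\vee$.
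Fix Hermitian metrics on $V$ and $\det G$. Let $\nu$ be the area measure, normalized to have mass one.

Step 1: The function $\Phi(\sigma)=\int_C\log|\sigma\omega(x)|^2d\nu$ is bounded below on $\SL(V^\vee)$.

Indeed, let $e_1,\ldots,e_n$ be a basis of $V$, let $c_1\le \cdots\le c_n$ be integers with sum zero.
Let $i_1<\cdots<i_r$ be the indices where $r_i=r(\langle e_1,\ldots,e_i\rangle)$ jumps. Then
$\omega(e_{i_1}\wedge\cdots\wedge e_{i_r})\ne 0$. Since $r_i\ge ri/n$, we have
$$
c_{i_1}+\cdots+c_{i_r}=rc_n-\sum_{i<n}r_i(c_{i+1}-c_i)\le \frac rn\sum_{i=1}^n c_i=0.
$$
By the Hilbert--Mumford criterion, the origin is not in the closure of the orbit of $\omega$.
So with respect to a fixed orthonormal basis of $\wedge^rV^\vee$, each $\sigma\omega$ has a coordinate $s\in H^0(\det G)$
whose sup norm is at least a positive constant independent of $\sigma$. On the other hand, the Poincar\'e--Lelong formula and Green's formula give
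$\int_C\log|s|d\nu\ge \log\sup|s|-c$, where $c$ does not depend on $s$. The claim follows.

Step 2: Let $P_\sigma(x)$ be the orthogonal projection of $V^\vee$ onto $\sigma(G_x^\vee)$, let
$\bar P_\sigma=\int_CP_\sigma d\nu$. For a traceless Hermitian operator $A$, we have
$$
\frac{d}{ds}\Big|_{s=0}\Phi(e^{sA}\sigma)=2\tr(A\bar P_\sigma).
$$
A smooth function which is bounded below on a complete Riemannian manifold has points with arbitrarily small gradient.
We apply this to a right invariant metric on $\SL(V^\vee)$. Since $\tr \bar P_\sigma=r$, we may choose
$\sigma$ such that $\bar P_\sigma$ is arbitrarily close to $\frac rn \mathrm{id}$.

Step 3: We use the norm $|A|^2=\tr(A^2)$ on Hermitian operators. The map $x\mapsto \sigma(G_x^\vee)$ to the Grassmannian is
holomorphic, of Pl\"ucker degree $\deg G$. Therefore the Dirichlet integral $\int_C|dP_\sigma|^2$ equals $4\pi\deg G$.
Since $|P_\sigma(x)|^2=r$, the variational characterization of $\lambda_1$, applied to the coordinates of $P_\sigma-\bar P_\sigma$, gives
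$$
\lambda_1\cdot \Area(C)\cdot (r-|\bar P_\sigma|^2)\le 4\pi\deg G\le 4\pi r\mu(F).
$$
By Step 2, $\lambda_1\cdot \Area(C)\cdot (1-\frac rn)\le 4\pi\mu(F)$. We conclude from $n\ge 2r$.
\end{proof}

\begin{cor}\label{beta}
There exists $g_0$ such that $\beta(C)\ge g/12$ for a very general curve $C$ of genus $g\ge g_0$.
\end{cor}

\begin{proof}
By Wu, Xue~\cite{WX} and Lipnowski, Wright~\cite{LW}, for every $\eta>0$, the Weil--Petersson probability that a closed hyperbolic surface of genus
$g$ has $\lambda_1>\frac{3}{16}-\eta$ tends to one as $g\to\infty$. So for each large $g$, there exists a curve
$C_0$ of genus $g$ whose hyperbolic metric has $\lambda_1>0.18$. Its area is $4\pi(g-1)$. Proposition~\ref{yy}
gives $\beta(C_0)\ge 0.09(g-1)\ge g/12$.

Fix integers $r\ge 1$ and $e$ with $e/r<g/12$. In a family of smooth curves, consider the locus of fibers which carry a
semistable bundle of rank $r$ and degree $e$ with at least $2r$ independent sections. It is constructible, since semistable bundles are bounded.
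It is stable under specialization, by Langton's theorem~\cite{La75} and semicontinuity. So it is closed, and it does not contain $C_0$.
There are only countably many pairs $(r,e)$.
\end{proof}


\section{Curves with high multiplicity}


\begin{prop}\label{tower}
Let $\Gamma\subset J$ be a curve through the origin, let $L\in \Gamma\setminus \{0\}$, let $b>0$ be a real number.
Then there exists a vector bundle $G$ on $C$ with the following properties:
\begin{itemize}
\item[a)] $L$ is a subsheaf of $G$, and the slopes of $G$ are at most $b$.
\item[b)] $h^0(G)>0$, and $b(\rank G-1)\le \deg G\le \delta(\Gamma)\cdot h^0(G)$.
\end{itemize}
\end{prop}

\begin{proof}
Let $f\colon B\to \Gamma$ be the normalization, let $d,m,\cM$ be as in Section~\ref{cj}. Let $M$ be the divisor $f^{-1}(0)$.
Choose $\gamma\in B$ with $f(\gamma)=L$. Note that $\gamma\notin M$. Let $p\colon S\to B$ and $q\colon S\to C$ be the
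projections of $S=B\times C$.

Step 1: We construct coherent sheaves $Q_i\ (i\ge 0)$ on $C$, and exact sequences
\begin{equation}\label{seq}
0\to L\to Q_i\to Q_{i-1}\to 0 \quad (i\ge 1),
\end{equation}
such that $Q_0$ is a torsion sheaf of length $d$.

Let $N$ be a general line bundle of degree $g(B)-1$ on $B$. Set
$$
\cM_i=\cM\otimes p^*(N(-i\gamma)),\quad Q_i=R^1q_*\cM_i.
$$
The restriction of $\cM_0$ to a general fiber of $q$ has no cohomology. Therefore $Q_0$ is torsion, and $q_*\cM_i=0$ for all $i\ge 0$.
By Riemann--Roch and~\eqref{sq},
$$
\chi(\cM_0)=\chi(N)\chi(\cO_C)+\frac12(\cM^2)=-d.
$$
So $Q_0$ has length $d$. The quotient $\cM_{i-1}/\cM_i$ is the line bundle $L$ on $\{\gamma\}\times C$. Pushing forward to $C$, we obtain~\eqref{seq}.

Step 2: There exists a vector space $U$ of dimension $m$, and injective linear maps $U\to H^0(Q_i)$ which commute with $Q_i\to Q_{i-1}$.

Indeed, let $U=H^0(N(M)|_M)$. Since $\cM$ is trivial on $M\times C$ and $\gamma\notin M$, we may identify the direct image on $C$ of
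$\cM_i(p^*M)/\cM_i$ with $U\otimes \cO_C$, compatibly in $i$. We obtain compatible exact sequences
$$
0\to q_*(\cM_i(p^*M))\to U\otimes \cO_C\to Q_i.
$$
The first term has no global sections, since $\cM_i(p^*M)$ restricts to a non-trivial line bundle of degree zero on a general fiber of $p$.

Step 3: Let $T_i=Q_i^{>b}$, so that $T_0=Q_0$. For $i\ge 1$, let $F_i\subseteq Q_i$ be the preimage of $T_{i-1}$.
It is an extension of $T_{i-1}$ by $L$, and it contains $T_i$. Set
$$
G_i=F_i/T_i.
$$
Being a subsheaf of $Q_i/T_i$, it is locally free, with slopes at most $b$. We have
\begin{equation}\label{num}
\deg T_i=\deg T_{i-1}-\deg G_i,\quad \rank T_i=\rank T_{i-1}+1-\rank G_i.
\end{equation}
Suppose $G_i\ne 0$. Because of its slopes, $G_i$ is not a quotient of $T_{i-1}$. So the map $L\to G_i$ is non-zero, hence injective.
Its cokernel is a quotient of $T_{i-1}$. Therefore
\begin{equation}\label{low}
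\deg G_i\ge b(\rank G_i-1)\ge 0.
\end{equation}

Step 4: $T_i=0$ for $i\gg 0$.

Indeed, $\deg T_i$ is a non-increasing sequence of non-negative integers. So $\deg G_i=0$ for $i\gg 0$, and then
$\rank G_i\le 1$ by~\eqref{low}. By~\eqref{num}, $\rank T_i$ is eventually non-decreasing. It is at most $d/b$, so it is
eventually constant. Thus for $i\gg 0$, $G_i$ has rank one and degree zero, that is $L\to G_i$ is an isomorphism.
Then $T_i\to T_{i-1}$ is an isomorphism as well. Let $T$ be the stable value of $T_i$.

If $\deg N(-i\gamma)<0$, then $\cM_i$ has no sections on any fiber of $q$, so $Q_i$ is locally free. Therefore $T$ is locally free.
Its slopes are positive, so $q^*T^\vee\otimes \cM$ has no sections on any fiber of $p$. It follows that
$p_*(q^*T^\vee\otimes \cM)=0$, and that $R=R^1p_*(q^*T^\vee\otimes \cM)$ is locally free. The Leray spectral sequences of $q$ and $p$ give
$$
\Hom(T,Q_i)=H^1(S,q^*T^\vee\otimes \cM_i)=H^0(B,R\otimes N(-i\gamma)).
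$$
The right hand side vanishes for $i\gg 0$. Since $T$ embeds in $Q_i$, we deduce $T=0$.

Step 5: Let $U_i\subseteq U$ be the preimage of $H^0(T_i)\subseteq H^0(Q_i)$. Then $U=U_0\supseteq U_1\supseteq \cdots$, and
$U_i=0$ for $i\gg 0$, by Steps 2 and 4. The image of $U_{i-1}$ in $H^0(Q_i)$ lies in $H^0(F_i)$, so $U_{i-1}/U_i$ embeds in $H^0(G_i)$.
Together with~\eqref{num}, this gives
$$
\sum_{i\ge 1}\deg G_i=d=\delta(\Gamma)\cdot m\le \delta(\Gamma)\cdot \sum_{i\ge 1}h^0(G_i).
$$
Both sums are finite, with non-negative terms, and $d>0$. So there exists $i$ such that $h^0(G_i)>0$ and $\deg G_i\le \delta(\Gamma)\cdot h^0(G_i)$.
By Step 3, $G=G_i$ has the required properties.
\end{proof}

\begin{thm}\label{diff}
Let $\Gamma\subset J$ be a curve through the origin such that $t=\delta(\Gamma)<\beta(C)/4$. Then $\Gamma\subseteq C_k-C_k$, where $k=\lfloor t\rfloor$.
\end{thm}

\begin{proof}
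Choose $b$ with $4t<b<\beta(C)$. Let $L\in \Gamma\setminus \{0\}$, let $G$ be given by Proposition~\ref{tower}, let $r$ be its rank.
We have $h^0(G)<2r$ by~\eqref{bn}. If $r\ge 2$, then
$$
b(r-1)\le \deg G<2rt\le 4t(r-1),
$$
a contradiction. Therefore $r=1$ and $h^0(G)=1$. So $G=\cO_C(X)$ for an effective divisor $X$ of degree at most $t$.
Since $L\subseteq G$, we have $L=\cO_C(X-Y)$, with $Y$ effective of the same degree. Therefore $L\in C_k-C_k$.
\end{proof}

Theorem~\ref{spec} follows from Theorem~\ref{diff} and Proposition~\ref{yy}.


\section{Curves on difference varieties}


\subsection{Nef divisors on powers of a curve}

On $C^n$, denote by $\xi_i$ the class of a fiber of the $i$-th projection, and by $\Delta_{ij}$ the diagonals.

\begin{prop}\label{nef}
Let $C$ be a very general curve of genus $g$. Let $r,n\ge 1$ be integers such that $r(r+1)n\le g$. Then
$$
\frac{2g-2}{r}\sum_{i=1}^n\xi_i-\sum_{i<j}\Delta_{ij}
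$$
is nef on $C^n$.
\end{prop}

\begin{proof}
A class which is nef on one fiber of a family is nef on a very general fiber~\cite[Proposition 1.4.14]{Lazbook}. So we may
take for $C$ a smooth member of $|H|$, on a K3 surface $S$ with $\Pic(S)=\Z H$ and $(H^2)=2g-2$.

We use two facts (see~\cite[Chapters 9 and 10]{Huy}). For $\rho\ge 1$, there exists a slope stable torsion free sheaf on $S$
with Mukai vector $(\rho,-H,s)$ if and only if $\rho s\le g$. A torsion free sheaf with $c_1=-H$ is slope stable if and only if
the first Chern class of every non-zero subsheaf is a negative multiple of $H$.

Let $s=\lfloor g/r\rfloor$, let $A$ be a slope stable sheaf with Mukai vector $(r,-H,s)$. Its double dual is also stable,
so $A$ is locally free by the maximality of $s$.

We claim that $H^1(A^\vee\otimes \cI_D)=0$ for every subscheme $D\subset S$ of length $n$. Otherwise, Serre duality gives a non-split extension
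$$
0\to A\to F\to \cI_D\to 0.
$$
Suppose $F$ has a non-zero subsheaf $F'$ whose first Chern class is a non-negative multiple of $H$. Since $A$ is stable, $F'\cap A=0$, and $F'$
maps isomorphically onto a subsheaf of finite colength of $\cI_D$. The extension splits over $F'$, so it comes from
$\Ext^1(\cI_D/F',A)$. This group is zero since $A$ is locally free, a contradiction. Therefore $F$ is stable.
Its Mukai vector is $(r+1,-H,s+1-n)$. But
$$
(r+1)(s+1-n)>(r+1)\Big(\frac gr-n\Big)=g+\frac gr-(r+1)n\ge g,
$$
which is impossible. The claim holds.

Therefore $H^0(S,A^\vee)$ generates the tautological bundle on $C^n$ whose fiber at $(p_1,\ldots,p_n)$ is
$H^0(A^\vee|_D)$, where $D=p_1+\cdots+p_n\subset C$. This bundle has a filtration whose $j$-th quotient is the pullback of
$A^\vee|_C$ from the $j$-th factor, twisted by $-\sum_{i<j}\Delta_{ij}$. So its determinant is globally generated, of class
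$(2g-2)\sum_i\xi_i-r\sum_{i<j}\Delta_{ij}$.
\end{proof}

Let $B$ be a smooth curve. We identify a morphism $u\colon B\to C$ with its graph in $B\times C$, and set $\deg u=0$ if $u$ is constant.
For two morphisms $u,u'$, possibly equal, $(u\cdot u')$ is the degree of the pullback of the diagonal under $(u,u')\colon B\to C^2$.
In particular, $(u^2)=-(2g-2)\deg u$. Under the assumptions of Proposition~\ref{nef}, we obtain
\begin{equation}\label{int}
\sum_{i<j}(u_i\cdot u_j)\le \frac{2g-2}{r}\sum_{i=1}^n\deg u_i
\end{equation}
for all morphisms $u_1,\ldots,u_n\colon B\to C$, distinct or not.

\subsection{The number of moving points}

\begin{proof}[Proof of Theorem~\ref{vg}]
By Corollary~\ref{beta} and Theorem~\ref{diff}, $\Gamma\subseteq C_k-C_k$ for some $k\le t$. So there exists a smooth curve $B$, and morphisms
$x_1,\ldots,x_k,y_1,\ldots,y_k\colon B\to C$, such that
$$
f\colon B\to J,\quad \gamma\mapsto \cO_C\Big(\sum_i x_i(\gamma)-\sum_i y_i(\gamma)\Big)
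$$
has image $\Gamma$. Let $d,m$ be as in Section~\ref{cj}, so that $t=d/m$. Consider the divisors $X=\sum_ix_i$ and $Y=\sum_iy_i$ on $B\times C$.
Decreasing $k$, we may suppose they have no common component. Write
$$
X-Y=\sum_{\alpha=1}^l n_\alpha u_\alpha,
$$
where the $u_\alpha\colon B\to C$ are distinct and $n_\alpha\ne 0$. Then $\Gamma\subseteq n_1C+\cdots+n_lC$, $\sum_\alpha n_\alpha=0$, and
$l\le \sum_\alpha|n_\alpha|=2k\le 2t$. It remains to bound $l$ in terms of $t^2/g$. Denote
$$
a=\sum_i(\deg x_i+\deg y_i)\ge \sum_\alpha\deg u_\alpha.
$$

Step 1: $(g-1)a\le 2d$. Indeed, $20k\le g$, so we may apply~\eqref{int} to $x_1,\ldots,x_k$ with $r=4$. We obtain
$$
(X^2)=-(2g-2)\sum_i\deg x_i+2\sum_{i<j}(x_i\cdot x_j)\le -(g-1)\sum_i\deg x_i.
$$
The same holds for $Y$. Since $(X\cdot Y)\ge 0$, formula~\eqref{sq} gives
$$
2d=-((X-Y)^2)\ge -(X^2)-(Y^2)\ge (g-1)a.
$$

Step 2: $\sum_{\alpha'\ne \alpha}(u_\alpha\cdot u_{\alpha'})\ge m$ for every $\alpha$.

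Indeed, let $\gamma$ be a point of $f^{-1}(0)$, of multiplicity $e$. Let $R=\cO_{B,\gamma}/\fm_\gamma^e$.
Since $k<\beta(C)\le \gon(C)$, the map $C_k\to \Pic^k(C)$ is a closed embedding. Therefore $X$ and $Y$ restrict to the same relative divisor $D$ over $R$.

Choose a rational function $z$ on $C$ which is regular, injective and unramified on the finite set $\{u_1(\gamma),\ldots,u_l(\gamma)\}$.
Set $z_\alpha=z\circ u_\alpha\in \cO_{B,\gamma}$. Then $\ord_\gamma(z_\alpha-z_{\alpha'})$ is the contribution to $(u_\alpha\cdot u_{\alpha'})$ of the fiber over $\gamma$.
Let $P$ be a polynomial with coefficients in $R$. The trace of multiplication by $P(z)$ on the free $R$-module $H^0(\cO_D)$
equals $\sum_iP(z\circ x_i)$, and also $\sum_iP(z\circ y_i)$. Therefore
$$
\sum_{\alpha'=1}^l n_{\alpha'}P(z_{\alpha'})=0 \text{ in } R.
$$
For $P(T)=\prod_{\alpha'\ne\alpha}(T-z_{\alpha'})$, this becomes $n_\alpha\prod_{\alpha'\ne \alpha}(z_\alpha-z_{\alpha'})=0$ in $R$. That is,
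$\sum_{\alpha'\ne\alpha}\ord_\gamma(z_\alpha-z_{\alpha'})\ge e$. The claim follows by summing over $\gamma$.

Step 3: Let $r$ be the largest integer with $r(r+1)l\le g$. Since $l\le 2t<g/24$, we have $r\ge 4$. Therefore
$$
\frac gl<(r+1)(r+2)<2r^2.
$$
Applying in turn Step 2, inequality~\eqref{int} for $u_1,\ldots,u_l$, and Step 1, we obtain
$$
lm\le 2\sum_{\alpha<\alpha'}(u_\alpha\cdot u_{\alpha'})\le \frac{4(g-1)a}{r}\le \frac{8d}{r}.
$$
So $t\ge rl/8$. Therefore $t^2\ge r^2l^2/64>gl/128$.
\end{proof}


\section{Seshadri constants of a very general Jacobian}


\begin{lem}\label{up}
Let $k\ge 1$ be an integer such that $2k<g$ and $k<\gon(C)$. Then $C_k-C_k$ has dimension $2k$, and $\delta(C_k-C_k)\le \sqrt{2kg}$.
\end{lem}

\begin{proof}
Let $\varphi\colon C_k\times C_k\to J$ be the difference map, with image $Z$. Since $-1$ acts trivially on the even cohomology of $J$,
the degree of $\varphi^*\theta$ is the same as for the addition map. The latter factors through $C_{2k}$, with degree $\binom{2k}{k}$.
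Poincar\'e's formula gives
$$
((\varphi^*\theta)^{2k})=\binom{2k}{k}\frac{g!}{(g-2k)!}.
$$
In particular, $\varphi$ is generically finite, and the left hand side is $\deg\varphi\cdot (\theta^{2k}\cdot Z)$.

Since $k<\gon(C)$, the scheme $\varphi^{-1}(0)$ is the diagonal. Its normal bundle is the tangent bundle of $C_k$, whose total
Chern class is $(1+x)^{k-g+1}e^{-\theta/(1+x)}$. Here $x$ is the class of $p+C_{k-1}$ for a point $p\in C$, and $(x^{k-i}\theta^i)=g!/(g-i)!$
(see~\cite[Chapters VII and VIII]{ACGH}). Segre classes push forward with multiplicity $\deg\varphi$ \cite[Proposition 4.2]{Fulton}, so
$$
\deg\varphi\cdot \mult_0(Z)=\int_{C_k}(1+x)^{g-k-1}e^{\theta/(1+x)}=\sum_{i=0}^k\binom gi\binom{g-k-1-i}{k-i}\ge \binom gk.
$$
The last inequality holds since all terms are positive if $2k<g$. We conclude
$$
\delta(Z)^{2k}\le \frac{(2k)!}{k!}\cdot \frac{(g-k)!}{(g-2k)!}\le (2kg)^k. \qedhere
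$$
\end{proof}

A general curve has gonality $\lfloor \frac{g+3}{2}\rfloor$, so Lemma~\ref{up} applies to it whenever $2k<g$. Moreover, $\delta_g=\sqrt[g]{g!}\le g$.
Therefore a general curve satisfies
\begin{equation}\label{even}
\delta_j\le \sqrt{gj} \quad \text{if $j$ is even, or $j=g$}.
\end{equation}

\begin{thm}\label{wj}
Let $C$ be a very general curve of genus $g\ge g_0$. The following properties hold:
\begin{itemize}
\item[a)] $w_j\ge \sqrt{gj}/48$ and $\sqrt[j]{w_1\cdots w_j}\ge \sqrt{gj}/80$, for $1\le j\le g$.
\item[b)] $w_j\le 160\sqrt{gj}$, for $1\le j\le g/2$. In particular, if $t>160\sqrt{gj}$, the Zariski closure of the union of the curves
with $\delta(\Gamma)<t$ has dimension at least $j$.
\end{itemize}
\end{thm}

\begin{proof}
a) Suppose $Z$ has dimension at least $j$, and $w(Z)<t<\sqrt{gj}/48$. Then $t<g/48$. By Theorem~\ref{vg}, all curves with $\delta(\Gamma)<t$
lie in a finite union of subvarieties $n_1C+\cdots+n_lC$, each of dimension at most $128t^2/g<j$. By Lemma~\ref{cov}, $Z$ lies in this
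union too, a contradiction. This proves the first inequality. The second follows from it, since $j!\ge (j/e)^j$ and $48\sqrt e<80$.

b) By Lemma~\ref{prod} and~\eqref{even},
$$
w_j^j\cdot (w_1\cdots w_j)\le w_1\cdots w_{2j}\le \delta_{2j}^{2j}\le (2gj)^j.
$$
From a), we obtain $w_j\le 160\sqrt{gj}$. The last assertion follows from Lemma~\ref{cov}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
The lower bound follows from Lemma~\ref{prod} and Theorem~\ref{wj} a). The upper bound follows from~\eqref{even} if $j$ is even or $j=g$.
In the remaining case, Lemma~\ref{prod} and~\eqref{even} give $\delta_j\le \delta_{j+1}\le \sqrt{g(j+1)}$.
\end{proof}

\begin{rem}
If $t>w(Z)$, then $Z$ is contained in every effective $\Q$-divisor of class $\theta$ with multiplicity at least $t$ at the origin.
So Theorem~\ref{wj} b) bounds from below the dimension of the common base locus of these divisors.
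We do not prove a matching upper bound, since we do not know whether this base locus is swept out by curves with $\delta(\Gamma)=O(t)$.
\end{rem}


\end{document}
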